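\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\M}{\mathcal M}
\newcommand{\sL}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\Prob}{\operatorname{Prob}_{\rm WP}^g}
\newcommand{\E}{\mathbb E_{\rm WP}^g}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{con*}{Construction}

\begin{document}

\title[Isoperimetry of random surfaces]{Large genus asymptotics for isoperimetric constants and the extremality of random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isoperimetry on a Weil--Petersson random hyperbolic surface $X$ of large genus $g$, and compare $X$ with all other surfaces of that genus. We prove that:
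\begin{enumerate}
\item for every $m=o(g)$, the shortest multi-geodesic cutting off a subsurface of Euler characteristic $-m$ has length asymptotic to $2m\log(g/m)$; for fixed $m$ this length is $2m\log g-(6m-2)\log\log g$ up to an error bounded in probability;
\item for $\log^2g\ll v\ll g$, the least perimeter enclosing area $v$ is $v\big(1-\frac{\pi^2+o(1)}{2\log^2(g/v)}\big)$, and this is also the maximum over moduli space;
\item the supremum of $\lambda_1\cdot\area$ over all Riemannian metrics of genus $g$ is asymptotic to $\pi g$, the value taken by $X$.
\end{enumerate}
The first statement answers questions of Nie, Wu and Xue. We also show that every hyperbolic surface of large genus has Cheeger constant at most $\frac1{2\sqrt2}+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

How expensive is it to cut a piece of given size out of a closed surface of genus $g$, and which surfaces are the hardest to cut? Mirzakhani \cite{Mir13} showed that a typical point of the moduli space $\M_g$, for the Weil--Petersson probability measure $\Prob$, is an expander. Here we find the cost of cutting such a surface at every scale $o(g)$. We also show that, for two basic measures of expansion, random surfaces are asymptotically the best possible. We refer to \cite{Pet26} for a recent survey of the subject.

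\subsection{Separating multi-geodesics}
For $X\in\M_g$ and $1\le m\le g-1$, the \emph{$m$-th geometric Cheeger constant} is
\[
H_m(X)=\min_\gamma\frac{\ell_\gamma(X)}{2\pi m},
\]
where $\gamma$ runs over the simple multi-geodesics cutting $X$ into two connected pieces, one of Euler characteristic $-m$. Put $\sL_{1,m}=\min_{m'\ge m}2\pi m'H_{m'}$. Our starting point is the following result.

\begin{thm*}[Nie--Wu--Xue \cite{NWX}]
Fix $m\ge1$ and let $\omega(g)\to\infty$. With probability tending to $1$,
\[
\sL_{1,m}(X)\ge 2m\log g-(6m-2)\log\log g-\omega(g).
\]
For $m=1$ the matching upper bound, with $+\omega(g)$, also holds.
\end{thm*}

Related results for figure-eight geodesics are in \cite{HSWX23,Hua26}. The last section of \cite{NWX} asks for the behavior of $H_m$ when $1\le m\le g-1$, and whether the bound above is sharp for every fixed $m$. Our first theorem treats all $m$ at once.

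\begin{theorem}\label{main}
For every $\epsilon>0$ there is $C>0$ such that for large $g$, with probability at least $1-\epsilon$, all $1\le m\le g-1$ satisfy
\[
-3\log\log\tfrac{3g}m-C\ \le\ \pi H_m(X)-\log\tfrac gm\ \le\ C\log\log\tfrac{3g}m+C\,\frac{\log g\,\log 2m}{m}.
\]
\end{theorem}

The second question has a positive answer.

\begin{theorem}\label{fixed}
Fix $m\ge1$ and let $\omega(g)\to\infty$. With probability tending to $1$, both $\sL_{1,m}(X)$ and $2\pi mH_m(X)$ lie within $\omega(g)$ of
\[
2m\log g-(6m-2)\log\log g.
\]
\end{theorem}

Passing to subsequences along which $m$ is constant or tends to infinity, we obtain:

\begin{corollary}
For every sequence $m=m(g)=o(g)$, the ratio $\pi H_m(X)/\log(g/m)$ tends to $1$ in probability.
\end{corollary}

\subsection{Isoperimetric profile}
Let $\I_X(v)$ be the infimum of the perimeters of domains of area $v$ in $X$. In the hyperbolic plane the ratio of least perimeter to area tends to $1$. We determine exactly how close a closed surface can come to this value on sets of sublinear size.

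\begin{theorem}\label{profile}
Let $v=v(g)$ satisfy $v/\log^2g\to\infty$ and $v/g\to0$. Then
\[
\sup_{X\in\M_g}\frac{\I_X(v)}{v}=1-\frac{\pi^2+o(1)}{2\log^2(g/v)}.
\]
For a Weil--Petersson random $X$, the ratio $\I_X(v)/v$ has the same expansion, with $o(1)$ tending to $0$ in probability.
\end{theorem}

\subsection{First eigenvalue of arbitrary metrics}
Let $\Lambda_1(g)$ be the supremum of $\lambda_1\cdot\area$ over all smooth Riemannian metrics on the closed orientable surface of genus $g$. Yang and Yau \cite{YY80} proved $\limsup\Lambda_1(g)/g\le4\pi$. This was improved by Karpukhin--Vinokurov \cite{KV22} and by Ros \cite{Ros23}, whose constant $4(3-\sqrt5)\pi\approx3.056\pi$ is the best we know of.

In the other direction, Hide and Magee \cite{HM23} constructed hyperbolic surfaces of growing genus with $\lambda_1\to\frac14$. Anantharaman and Monk \cite{AM25} proved that $\lambda_1(X)\to\frac14$ in probability for the Weil--Petersson measure; see also \cite{HMT25}. Thus $\liminf\Lambda_1(g)/g\ge\pi$. We close this gap. Below, $h$ denotes the Cheeger constant.

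\begin{theorem}\label{metrics}
There is $C>0$ such that every smooth Riemannian metric on a closed orientable surface of genus $g\ge2$ satisfies
\[
\lambda_1\cdot\area\le\pi g+\frac{Cg}{\log^2g},\qquad h^2\cdot\area\le\frac\pi2\,g+\frac{Cg}{\log^2g}.
\]
Consequently $\Lambda_1(g)\sim\pi g$, and Weil--Petersson random surfaces are asymptotically extremal among all Riemannian metrics.
\end{theorem}

\subsection{Cheeger constant}
Budzinski, Curien and Petri \cite{BCP22} proved that $h(X)\le\frac2\pi+o(1)$ for all $X\in\M_g$. Mirzakhani \cite{Mir13} proved that $h(X)\ge\frac{\log2}{2\pi+\log2}-o(1)$ for typical $X$. We improve both bounds.

\begin{corollary}\label{cheeger}
Every $X\in\M_g$ has $h(X)\le\frac1{2\sqrt2}+O(\log^{-2}g)$. For every $\epsilon>0$, with probability tending to $1$,
\[
0.2154\ldots-\epsilon=\frac{\log2}{\sqrt{\pi^2+\log^22}}-\epsilon\ \le\ h(X)\ \le\ \frac1{2\sqrt2}+\epsilon=0.3535\ldots+\epsilon.
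\]
\end{corollary}

We do not determine the exact value of $h(X)$, nor the coefficient of $\log\log$ in Theorem \ref{main} when $m$ grows. See Section \ref{questions}.

\medskip
\noindent\textbf{Strategy of the proofs.}
The lower bounds come from Mirzakhani's first moment method, made uniform in $m$. The upper bound in Theorem \ref{main} rests on a deterministic construction. By the pigeonhole principle, some point is close to $K$ different lifts of the boundary of a given subsurface. Joining it to all of them should raise $|\chi|$ by $K-1$ at the cost of $K$ arcs. For large $K$ this saves the factor $2$ lost in the usual ball-growing argument.

The difficulty is that these arcs can be topologically dependent. We avoid counting them by means of the functional
\[
F_r=\cosh r\cdot\Per-\sinh r\cdot\area.
\]
It is submodular, it decreases under straightening, and it behaves well under projection from the universal cover.

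The same functional gives Theorem \ref{fixed}. It shows that two ``balanced'' subsurfaces, in the spirit of the balanced graphs of \cite{ER60}, cannot meet without creating a subsurface that is too dense to occur. This replaces the use of the McShane identity in \cite{NWX}.

Theorem \ref{metrics} uses a map to a Hilbert sphere in place of the holomorphic maps of \cite{YY80,KV22,Ros23}. Maps of this kind are due to Besson--Courtois--Gallot \cite{BCG95}, and appear in the work of Song \cite{Son24} on random harmonic maps. Cutting by a random hyperplane is an idea from \cite{GW95}; for regular graphs compare \cite{Lyo17}.

\subsection*{Plan of the paper}
Sections \ref{prelim} and \ref{straight} contain the background and the properties of $F_r$. Theorem \ref{main} is proved in Sections \ref{lower} and \ref{upper}, and Theorem \ref{fixed} in Section \ref{secfixed}. Section \ref{secmetrics} proves Theorem \ref{metrics}, and Section \ref{secprofile} proves Theorem \ref{profile} and Corollary \ref{cheeger}. Section \ref{questions} lists some questions.

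\section{Preliminaries}\label{prelim}

The letters $c,C$ denote positive constants which may change from line to line. For $\mathbf x\in\mathbb R_{\ge0}^n$ we write $|\mathbf x|=\sum x_i$.

\subsection{Weil--Petersson volumes}
We use the following facts from \cite{Mir07,Mir13,MZ15,MP19}, in the form given in \cite[Section 4]{NWX}.
\begin{itemize}
\item[(V1)] $V_{g,n}(\mathbf x)$ is a polynomial of degree $6g-6+2n$ with nonnegative coefficients, and
\[
V_{g,n}(\mathbf x)\le V_{g,n}\prod_i\frac{\sinh(x_i/2)}{x_i/2}\le V_{g,n}e^{|\mathbf x|/2}.
\]
For fixed $n$, the first inequality is an equality up to a factor $1+O(|\mathbf x|^2/g)$.
\item[(V2)] With $w_j=(4\pi^2)^j(j-1)!/\sqrt j$, we have $V_{g,n}\le Cw_{2g-2+n}$ and $V_g\ge cw_{2g-2}$. For fixed $n,j$ with $2g'-2+n=2g-2-j$, we have $V_{g',n}/V_g\sim(8\pi^2g)^{-j}$.
\item[(V3)] Fix $j,q,n_1,\dots,n_q$. The sum of $V_{g_1,n_1}\cdots V_{g_q,n_q}$ over all genera with $2g_i-2+n_i\ge1$ and $\sum(2g_i-2+n_i)=2g-2-j$ is $O(g^{-j-q+1}V_g)$.
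\end{itemize}
Moreover, the systole is less than $\epsilon$ with probability $O(\epsilon^2)$ \cite{Mir13}.

\subsection{Mirzakhani's integration formula}
Let $\Gamma$ be an ordered multicurve with $k$ components, and let $\Phi\ge0$ be a function of their lengths. By \cite{Mir07}, the sum of $\Phi$ over the mapping class group orbit of $\Gamma$ has expectation
\[
\frac{C_\Gamma}{V_g}\int_{\mathbb R_{\ge0}^k}\Phi(\mathbf x)\,V_\Gamma(\mathbf x)\,x_1\cdots x_k\,d\mathbf x.
\]
Here $C_\Gamma\le1$, and $V_\Gamma(\mathbf x)$ is the product of the volumes of the moduli spaces of the complementary pieces. A piece may be restricted to a Borel subset of its moduli space, whose volume then replaces the corresponding factor. If $\Gamma$ bounds one or two disjoint planar subsurfaces with connected complement of large genus, then $C_\Gamma=1$.

\section{Straightening of domains}\label{straight}

Fix $X\in\M_g$. A \emph{geodesic subsurface} $\Sigma$ is a finite disjoint union of compact subsurfaces with geodesic boundary and of simple closed geodesics. A geodesic component is viewed as an annulus of width zero, so it contributes twice its length to $\ell(\partial\Sigma)$. In all cases $\area(\Sigma)=2\pi|\chi(\Sigma)|$.

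We write $N_t(G)$ for the closed $t$-neighborhood of a set $G$. We call $N_t(\Sigma)$ \emph{embedded} if the normal segments of length $t$ leaving $\partial\Sigma$ are disjoint and stay outside $\Sigma$. At the first $t$ where this fails, there is an essential simple arc of length $2t$ outside $\Sigma$.

A \emph{domain} is a compact subsurface with piecewise smooth boundary. When taking unions and intersections, we tacitly put domains in general position by arbitrarily small perturbations.

\begin{con*}
Let $A$ be a domain. Each maximal disc bounded by a contractible component of $\partial A$ is added to $A$ or removed from $A$, so as to agree with its surroundings. The remaining boundary curves are then moved to their geodesic representatives, and annuli are collapsed. The result is a geodesic subsurface $A^*$, the \emph{straightening} of $A$. For a union of domains and segments we straighten a thin regular neighborhood.
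\end{con*}

Straightening preserves inclusions. If $A$ is connected, then $A^*$ is connected or empty. For $r\ge0$ put
\[
F_r(A)=\cosh r\,\Per(A)-\sinh r\,\area(A),\qquad F_r^*(\Sigma)=\ell(\partial\Sigma)-\sinh r\,\area(\Sigma).
\]
Perimeter is submodular, so
\begin{equation}\label{submod}
F_r(A_1\cup A_2)+F_r(A_1\cap A_2)\le F_r(A_1)+F_r(A_2).
\end{equation}
A direct computation gives, when $N_{r+s}(\Sigma)$ is embedded,
\begin{equation}\label{collar}
F_r(N_{r+s}(\Sigma))=\ell(\partial\Sigma)\cosh s-\sinh r\,\area(\Sigma).
\end{equation}
For a geodesic segment $a\subset\Hy$ it gives $F_r(N_r(a))=2\ell(a)+2\pi\sinh r$.

The next lemma is close to the description of isoperimetric regions in \cite{AM99}.

\begin{lemma}\label{F}
Let $A$ be a domain and $r,s\ge0$.
\begin{enumerate}
\item $F_r(A)\ge F_r^*(A^*)$ and $|\area(A)-\area(A^*)|\le\Per(A)$.
\item If $A$ is connected, $A^*=\Sigma$, and $A$ contains the embedded neighborhood $N_{r+s}(\Sigma)$, then $F_r(A)\ge F_r(N_{r+s}(\Sigma))$.
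\item A domain $A\subset\Hy$ has $F_r(A)\ge0$. If it contains a ball of radius $r$, then $F_r(A)\ge2\pi\sinh r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a component $\beta$ of $\partial A$, let $\sigma(\beta)$ be the signed area swept out when the geodesic $\beta^*$, or a point if $\beta$ is contractible, is homotoped to $\beta$. Then $\area(A)=\area(A^*)+\sum_\beta\sigma(\beta)$.

If $\beta$ is contractible, then $|\sigma(\beta)|\le\ell(\beta)$ by the isoperimetric inequality. Otherwise use Fermi coordinates $(\rho,t)$ on the annular cover of $\beta^*$, with $\rho>0$ on the outer side. Then
\[
\sigma(\beta)=\int_\beta\sinh\rho\,dt,\qquad \ell(\beta)\ge\int_\beta\cosh\rho\,|dt|,\qquad \int_\beta dt=\ell(\beta^*).
\]
Hence $|\sigma(\beta)|\le\ell(\beta)$, and
\[
\cosh r\,\ell(\beta)-\sinh r\,\sigma(\beta)\ \ge\ \int_{\beta\cap\{dt>0\}}\cosh(\rho-r)\,dt\ \ge\ \ell(\beta^*).
\]
Summing over $\beta$ proves (1).

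In (2), each boundary curve of $\Sigma$ is parallel to a component $\beta$ lying in $\{\rho\ge r+s\}$. For this $\beta$ the last bound improves to $\ell(\beta^*)\cosh s$. Now compare with \eqref{collar}.

For (3), write $\area(A)=2\pi(\cosh u-1)$. The isoperimetric inequality gives $\Per(A)\ge2\pi\sinh u$. Therefore $F_r(A)\ge2\pi(\sinh(u-r)+\sinh r)$.
\end{proof}

\begin{lemma}\label{interp}
Let $\Sigma$ be a connected geodesic subsurface, and let $N_s(\Sigma)$ be embedded with perimeter $B$. Let $G$ be a connected union of $N_s(\Sigma)$ and finitely many geodesic segments of total length $T$. For every integer $j$ with $0\le j\le|\chi(N_r(G)^*)|-|\chi(\Sigma)|$, there is a connected geodesic subsurface $\Sigma'\supset\Sigma$ with
\[
|\chi(\Sigma')|=|\chi(\Sigma)|+j,\qquad \ell(\partial\Sigma')\le B+2T+4rj.
\]
\end{lemma}

\begin{proof}
Attach the segments to $N_s(\Sigma)$ piece by piece, keeping the set connected, each piece meeting the current set only at endpoints. A piece raises $|\chi|$ of the straightening by $0$ or $1$. It raises the perimeter by at most twice its length.

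Every loop in $N_r(G)$ is homotopic to a concatenation of paths in $G$ and segments of length at most $2r$ with endpoints on $G$. So after $G$ is complete, and as long as the straightening is smaller than $N_r(G)^*$, attaching one such segment enlarges it. Attach these in pieces too, and stop when $|\chi|$ has grown by $j$. At most $j$ extra segments are used. Lemma \ref{F}(1) with $r=0$ bounds the boundary length.
\end{proof}

\section{Lower bound}\label{lower}

Fix $h_0\in(\frac1{2\pi},\frac{\log2}\pi)$ and $\omega\ge10$. Put
\[
\lambda(x)=\log\frac gx-3\log\log\frac{3g}x-\omega .
\]

\begin{proposition}\label{low}
With probability at least $1-Ce^{-\omega}-o(1)$, all $1\le m\le g-1$ satisfy $\pi H_m(X)\ge\max\{\lambda(m),\pi h_0\}$.
\end{proposition}

\begin{proof}
Let $Z_m(L)$ count the multi-geodesics of length at most $L$ that occur in the definition of $H_m$. If the two pieces have types $(g_0,k)$ and $(g_1,k)$, then (V2) gives
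\[
\frac{V_{g_0,k}V_{g_1,k}}{V_g}\le C\binom{2g-2}{m}^{-1}.
\]
The integration formula bounds $\E[Z_m(L)]$ by
\begin{equation}\label{first}
\sum_k\frac1{k!\,V_g}\int_{|\mathbf x|\le L}V_{g_0,k}(\mathbf x)V_{g_1,k}(\mathbf x)\,x_1\cdots x_k\,d\mathbf x .
\end{equation}

Apply the last inequality of (V1) to both factors. This gives
\[
\E[Z_m(L)]\le C\binom{2g-2}m^{-1}e^L\sum_k\frac{L^{2k}}{k!\,(2k)!}\le C\binom{2g-2}m^{-1}e^{L+CL^{2/3}} .
\]
Take $L=2\pi h_0m$. The binomial coefficient is at least $4^m/(2m+1)$, and it tends to infinity for fixed $m$. Since $e^{2\pi h_0}<4$, the sum over $m$ tends to $0$ by dominated convergence.

It remains to treat those $m$ with $\lambda(m)>\pi h_0>\frac12$. Take $L=mt$ with $t=2\lambda(m)$. The polynomial $V_{g_0,k}(\mathbf x)$ has degree $3m-k$. So for $|\mathbf x|\le L$,
\[
V_{g_0,k}(\mathbf x)\le t^{3m-k}V_{g_0,k}(\mathbf x/t)\le t^{3m-k}e^{m/2}V_{g_0,k}.
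\]
For the other factor, (V1) gives $V_{g_1,k}(\mathbf x)\prod x_i\le V_{g_1,k}e^{|\mathbf x|/2}$. Moreover
\[
\int_{|\mathbf x|\le L}e^{|\mathbf x|/2}d\mathbf x\le2e^{L/2}\frac{L^{k-1}}{(k-1)!}.
\]
Insert these bounds in \eqref{first} and use $\binom{2g-2}m\ge(g/m)^m$. Since $1\le t\le2\log\frac{3g}m$, we get
\[
\E[Z_m(L)]\le C\,e^{3m/2}\,t^{3m}\,e^{m\lambda(m)}(m/g)^m\le C\,(8e^{3/2-\omega})^m .
\]
The sum over $m$ is at most $Ce^{-\omega}$.
\end{proof}

This proves the lower bound in Theorem \ref{main}. We next remove the requirement that the complement be connected.

\begin{lemma}\label{lowall}
Suppose that $X$ satisfies the conclusion of Proposition \ref{low}. Let $\Sigma$ be a connected geodesic subsurface with $1\le m=|\chi(\Sigma)|\le g-1$. Then
\[
\ell(\partial\Sigma)\ge2\pi h_0m,\qquad \ell(\partial\Sigma)\ge\min\{2m\lambda(m),\,c_\omega g\},
\]
where $c_\omega>0$ depends only on $\omega$. If $\ell(\partial\Sigma)<2\pi h_0(g-1)$, then $\Sigma$ lies in a connected geodesic subsurface $\Sigma^+$ with connected complement, $|\chi(\Sigma^+)|\le g-1$, and $\partial\Sigma^+\subset\partial\Sigma$.
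\end{lemma}

\begin{proof}
Each component of $X\setminus\Sigma$ has connected complement. If all of them have $|\chi|\le g-1$, then $\ell(\partial\Sigma)\ge2\pi h_0(2g-2-m)\ge2\pi h_0(g-1)$, and we are done.

Otherwise let $\Sigma^+$ be the complement of the largest component, and $m^+=|\chi(\Sigma^+)|\ge m$. Then $\ell(\partial\Sigma)\ge2m^+\max\{\lambda(m^+),\pi h_0\}$. If $\lambda(m^+)\ge1$, then $x\lambda(x)$ is increasing on $[m,m^+]$. If not, $m^+$ is at least a constant multiple of $g$.
\end{proof}

\section{Upper bound}\label{upper}

\subsection{Enlarging a subsurface}
The next lemma holds on every $X\in\M_g$. In it, $d_0$ is a sufficiently large absolute constant.

\begin{lemma}\label{star}
Let $\Sigma\ne X$ be a connected geodesic subsurface and $K\ge2$ an integer. Let $B\ge\ell(\partial\Sigma)$ and $d\ge d_0$ satisfy $B\sinh d\ge K\area(X)$. Then there is a connected geodesic subsurface $\Sigma'\supset\Sigma$ such that $j=|\chi(\Sigma')|-|\chi(\Sigma)|$ lies in $[1,K-1]$ and
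\[
\ell(\partial\Sigma')\le B+2j\,\frac K{K-1}\,(d+3\log d).
\]
\end{lemma}

\begin{proof}
Define $s,\Lambda,r$ by
\[
\ell(\partial\Sigma)\cosh s=B,\qquad \pi\sinh r=\Lambda=\frac K{K-1}(d+1).
\]
For large $d_0$ we have $2r\le d$ and $1+2r\le3\log d$. Write $F=F_r$. Note that $F_r^*=\ell(\partial\,\cdot)-2\Lambda|\chi|$.

\smallskip\noindent\textbf{Step 1: a short arc.}
Suppose that $N_{s+d/2}(\Sigma)$ is not embedded. Then an essential simple arc of length at most $d$ can be attached to an embedded $N_{s'}(\Sigma)$ with $s'\le s$. Straightening gives $j=1$ and $\ell(\partial\Sigma')\le B+2d$. From now on we assume that $N_{s+d/2}(\Sigma)$ is embedded.

\smallskip\noindent\textbf{Step 2: a star.}
The normal segments of length $d$ leaving $N_s(\Sigma)$ do not return to it. Counted with multiplicity, they sweep out area at least $B\sinh d\ge K\area(X)$. So some point $p$ lies on $K$ of them.

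Let $\Pi:\Hy\to X$ be the covering map and $\tilde p$ a lift of $p$. We obtain segments $a_1,\dots,a_K$ of length at most $d$, starting at $\tilde p$. They end on $K$ different components of $\Pi^{-1}(N_s(\Sigma))$, because they are perpendicular to different boundary lines of one component of $\Hy\setminus\Pi^{-1}(\Sigma)$. Put
\[
G=N_s(\Sigma)\cup\bigcup_i\Pi(a_i).
\]
If $|\chi(N_r(G)^*)|\ge|\chi(\Sigma)|+K-1$, then Lemma \ref{interp} with $j=K-1$ finishes the proof. So assume
\begin{equation}\label{small}
|\chi(N_r(G)^*)|\le|\chi(\Sigma)|+K-2 .
\end{equation}

\smallskip\noindent\textbf{Step 3: a level set.}
Let $A=N_{r+s}(\Sigma)$, $\tilde A=\Pi^{-1}(A)$ and $S=\bigcup_iN_r(a_i)$. Each $N_r(a_i)$ contains the ball of radius $r$ about $\tilde p$. By \eqref{submod} and Lemma \ref{F}(3), adding them one at a time gives $F(S)\le2Kd+2\Lambda$.

On the other hand, $K$ different components of $S\cap\tilde A$ contain a ball of radius $r$, centered at the other ends of the $a_i$. So $F(S\cap\tilde A)\ge2K\Lambda$, and therefore
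\begin{equation}\label{gain}
F(S)-F(S\cap\tilde A)\le2Kd-2(K-1)\Lambda<0 .
\end{equation}

Let $E_k\subset X$ be the set of points with at least $k$ lifts in $S$. We have
\[
F(A\cup E_k)-F(A)=\cosh r\,\big(\ell(\partial E_k\setminus A)-\ell(\partial A\cap E_k)\big)-\sinh r\,\area(E_k\setminus A).
\]
Sum this over $k\ge1$. The three terms satisfy
\[
\sum_k\ell(\partial E_k\setminus A)\le\ell(\partial S\setminus\tilde A),\qquad \sum_k\ell(\partial A\cap E_k)=\ell(\partial\tilde A\cap S),
\]
\[
\sum_k\area(E_k\setminus A)=\area(S\setminus\tilde A).
\]
So the sum is at most the left side of \eqref{gain}. Hence $F(A\cup E_k)<F(A)$ for some $k$. Note that $A\cup E_k\subset N_r(G)$.

\smallskip\noindent\textbf{Step 4: conclusion.}
Let $W_0$ be the component of $A\cup E_k$ containing $A$. Either $F(W_0)<F(A)$, or another component $W$ has $F(W)<0$.

In the first case take $\Sigma'=W_0^*$. Lemma \ref{F}(2) shows that $j\ge1$, and \eqref{small} shows that $j\le K-2$. By Lemma \ref{F}(1) and \eqref{collar}, $\ell(\partial\Sigma')<B+2\Lambda j$.

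In the second case $\ell(\partial W^*)<2\Lambda|\chi(W^*)|$, so $|\chi(W^*)|\ge1$. The subsurfaces $W^*$ and $\Sigma$ have disjoint interiors and lie in $N_r(G)^*$. So $|\chi(W^*)|\le K-2$. If they meet, take $\Sigma'=\Sigma\cup W^*$.

Suppose they do not meet. The set $W$ carries a nonabelian subgroup of $\pi_1(X)$, so its lift to the corresponding cover cannot lie in a funnel. Thus $W$ meets $W^*$, and $W^*$ is within distance $s+d+r$ of $\Sigma$. Along a shortest path from $\Sigma$ to $W^*$, join $W^*$ to a disjoint $N_{s'}(\Sigma)$, $s'\le s$, by an arc of length at most $d+r$. The straightening $\Sigma'$ of the union has $j=|\chi(W^*)|+1$ and
\[
\ell(\partial\Sigma')\le B+2\Lambda(j-1)+2(d+r).\qedhere
\]
\end{proof}

\begin{proposition}\label{all}
For every $X\in\M_g$ and $1\le m\le g-1$, there is a connected geodesic subsurface $\Sigma$ with $|\chi(\Sigma)|=m$ and
\[
\ell(\partial\Sigma)\le L_m:=2m\log\tfrac gm+Cm\log\log\tfrac{3g}m+C\log g\,\log2m .
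\]
\end{proposition}

\begin{proof}
Let $K_0=1+\lceil\log\frac{3g}m\rceil$, and let $C_1$ be a large constant. For $0\le i<m$ put $D_i=\log\frac{2C_1K_0g}{i+1}$ and
\[
b_i=2\Big(1+\frac1{K_0-1}+\frac1{m-i}+\frac2{i+1}\Big)(D_i+3\log D_i).
\]
Put $B_i=4\log4g+\sum_{i'<i}b_{i'}$, so that $B_i\ge i+1$.

Start from a systole, whose length is at most $2\log4g$ \cite{Bus10}. Suppose we have $\Sigma$ with $|\chi(\Sigma)|=i<m$ and $\ell(\partial\Sigma)\le B_i$. Apply Lemma \ref{star} with
\[
B=B_i,\qquad K=\min\{K_0,\ m-i+1,\ i+2\},\qquad d=\log\frac{C_1K_0g}{i+1}.
\]
If $i\le i'\le i+K-2$, then $i'\le2i$ and $i'<m$. It follows that $2\frac K{K-1}(d+3\log d)\le b_{i'}$. Hence $\ell(\partial\Sigma')\le B_{i+j}$ with $i+j\le m$, and we eventually reach $|\chi|=m$.

It remains to bound $B_m$. The average of the $D_i$ is at most $\log\frac gm+\log K_0+C$. By concavity, the average of $\log D_i$ is at most $\log\log\frac{3g}m+C$. The term $\frac1{K_0-1}$ contributes $O(m)$, and the two harmonic terms contribute $O(\log g\,\log2m)$.
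\end{proof}

\subsection{Proof of Theorem \ref{main}}
We must make the complement connected while keeping $|\chi|=m$. Outside an event of probability $\epsilon$, the conclusion of Proposition \ref{low} holds for a fixed $\omega$, and the systole is at least a constant $10\delta$, where $0<\delta<1$. Constants may now depend on $\epsilon$. It suffices to prove the following.

\smallskip
\emph{Claim. There is a connected embedded graph in $X$ with connected complement, $\chi\le-m$, and length at most $\frac12L_m+Cm$.}
\smallskip

Indeed, delete edges lying on cycles until $\chi=-m$. Both the graph and its complement stay connected. A regular neighborhood of the graph and its complement then have negative Euler characteristic. So straightening gives $2\pi mH_m\le L_m+Cm$, as required.

Let $c_0>0$ be small. If $m\ge c_0g$, take the Voronoi graph of a maximal $\delta$-separated subset of $X$. It has length $O(g)=O(m)$, and contains a connected subgraph whose complement is one disc. This proves the claim in that case.

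Let $m\le c_0g$. Since $L_m\le Cm\log\frac{3g}m$, Lemma \ref{lowall} applies to the subsurface of Proposition \ref{all} and gives $\Sigma^+$. Put $m^+=|\chi(\Sigma^+)|$. By Proposition \ref{low},
\[
c\,m^+\log\frac{3g}{m^+}\le\ell(\partial\Sigma^+)\le Cm\log\frac{3g}m .
\]
So $m\le m^+\le Cm$ if $c_0$ is small.

Choose a maximal $\delta$-separated set $Q$ among the points of $\Sigma^+$ at distance at least $\delta$ from the boundary. Then $|Q|=O(m)$. The cut locus of $\partial\Sigma^+\cup Q$ in $\Sigma^+$ is a graph with $O(m)$ edges, lying within $2\delta$ of that set. An edge adjacent to a point of $Q$ has bounded length. An edge between two boundary arcs has, in Fermi coordinates on either side, length at most
\[
\int\cosh\rho\,dt+\int|d\rho|\le\int dt+\int\sinh\rho\,dt+4\delta .
\]
So the total length is at most $\frac12(\ell(\partial\Sigma^+)+\area(\Sigma^+))+Cm$. This graph contains a deformation retract of $\Sigma^+$, which proves the claim.\qed

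\section{Subsurfaces of fixed complexity}\label{secfixed}

In this section $m$ is fixed, and constants may depend on it. We may assume that $\omega(g)\le\log\log g$. Put
\[
L=2m\log g-(6m-2)\log\log g+\omega(g),\qquad k=m+2 .
\]
We have $\sL_{1,m}\le2\pi mH_m$, and the lower bound for $\sL_{1,m}$ is in \cite{NWX}. So for Theorem \ref{fixed} it suffices to find, with probability tending to $1$, a $k$-holed sphere with connected complement and boundary length at most $L$.

\subsection{Balanced subsurfaces}
The \emph{spine} of a surface with geodesic boundary is the cut locus of the boundary. The \emph{width} of an edge is the length of its projection to either side. The retraction to the spine is $1$-Lipschitz when edges are given their widths.

The widths identify $\M_{0,k}(\mathbf x)$ with the space of planar metric ribbon graphs with perimeters $\mathbf x$. As the widths are scaled to infinity, the rescaled Weil--Petersson volume form converges pointwise on each top-dimensional cell to Kontsevich's form, which is a positive multiple of Lebesgue measure \cite{Mon09,Do10}.

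Fix a connected planar trivalent graph $\mathcal G$ with $3m$ edges, and put $\eta=1/(12m)$. We call a $k$-holed sphere $\Sigma\subset X$ \emph{balanced} if:
\begin{itemize}
\item its complement is connected and $L-1\le\ell(\partial\Sigma)\le L$;
\item its spine is $\mathcal G$, and all widths lie between $(1-\eta)\frac L{6m}$ and $(1+\eta)\frac L{6m}$.
\end{itemize}

Let $Z_0$ be the number of balanced subsurfaces, and let $b(\mathbf x)$ be the volume of the corresponding subset of $\M_{0,k}(\mathbf x)$. Fatou's lemma gives $\int b(\mathbf x)\,d\mathbf x\ge cL^{3m-1}$. By the integration formula, (V1) and (V2),
\begin{equation}\label{mean}
\E[Z_0]\sim\frac{(8\pi^2g)^{-m}}{k!}\int b(\mathbf x)\,e^{|\mathbf x|/2}\,d\mathbf x\ \ge\ c\,e^{\omega(g)/2}\to\infty .
\end{equation}

\begin{lemma}\label{balanced}
If $\Sigma$ is balanced and $\Sigma'\subsetneq\Sigma$ is a connected geodesic subsurface, then $\ell(\partial\Sigma')\ge(|\chi(\Sigma')|+\frac14)L/m$.
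\end{lemma}

\begin{proof}
Let $\mathcal G'$ consist of the edges whose dual orthogeodesics meet $\Sigma'$. It is connected and has no vertex of degree one. The subsurface $\Sigma'$ lies in its thickening, so $|\chi(\Sigma')|\le|\chi(\mathcal G')|$. The boundary $\partial\Sigma'$ runs along each edge of $\mathcal G'$ at least twice.

If $\mathcal G'=\mathcal G$, then $\ell(\partial\Sigma')\ge L-1$, while $|\chi(\Sigma')|\le m-1$. Otherwise $\mathcal G'$ has a vertex of degree two, and hence at least $3|\chi(\mathcal G')|+1$ edges. Then $\ell(\partial\Sigma')\ge(1-\eta)(|\chi(\Sigma')|+\frac13)L/m$, which suffices.
\end{proof}

Call a connected geodesic subsurface $U$ \emph{dense} if
\[
|\chi(U)|\le3m+1,\qquad \ell(\partial U)\le\big(|\chi(U)|-\tfrac15\big)L/m .
\]
Let $Z$ count the balanced subsurfaces that lie in no dense $U$.

\begin{lemma}\label{loss}
$\E[Z_0-Z]\le g^{-1/5+o(1)}$.
\end{lemma}

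\begin{proof}
We count pairs $\Sigma\subset U$, applying the integration formula to $\partial\Sigma\cup\partial U$. The pieces inside $U$ have boundedly many topological types, and contribute a polynomial in $L$. By (V1) and (V3), the pieces outside $U$ contribute $O(e^{\ell(\partial U)/2}g^{-|\chi(U)|})$. Since $e^{L/2m}=g^{1+o(1)}$, this is at most $g^{-1/5+o(1)}$.
\end{proof}

\begin{lemma}\label{disjoint}
For large $g$, the subsurfaces counted by $Z$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that two of them, $\Sigma_1\ne\Sigma_2$, meet. Define $r$ by $2\pi\sinh r=L/m$, so that $r=O(\log\log g)$. Each $A_i=N_r(\Sigma_i)$ is embedded, since otherwise attaching an arc of length at most $2r$ gives a dense subsurface. By \eqref{collar}, $F_r(A_i)=\ell(\partial\Sigma_i)-L\le0$.

Let $W$ be a component of $A_1\cap A_2$. If $W^*$ is nonempty, it lies in both $\Sigma_1$ and $\Sigma_2$, so it is a proper subsurface of each. Then $F_r(W)\ge L/4m$ by Lemmas \ref{F}(1) and \ref{balanced}. If $W^*$ is empty, then $W$ lifts to $\Hy$, and Lemma \ref{F}(3) gives $F_r(W)\ge0$. It gives $F_r(W)\ge L/m$ when $W$ contains a point of $\Sigma_1\cap\Sigma_2$.

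Therefore $F_r(A_1\cap A_2)\ge L/4m$. By \eqref{submod} and Lemma \ref{F}(1), the subsurface $U=(A_1\cup A_2)^*$ satisfies
\[
\ell(\partial U)\le\big(|\chi(U)|-\tfrac14\big)L/m .
\]
It contains $\Sigma_1$, so it is not dense. Hence $|\chi(U)|>3m+1$.

The surface $\Sigma_2$ has bounded area, and no short closed geodesic by Lemma \ref{balanced}. So all its points are within bounded distance of $\partial\Sigma_2$. Adding boundedly many segments of bounded length to $\Sigma_1\cup\partial\Sigma_2$, we get a connected set $G$ with $A_1\cup A_2\subset N_{r+C}(G)$. Lemma \ref{interp} now gives a subsurface containing $\Sigma_1$, with $|\chi|=3m+1$ and boundary length at most $3L+O(r)$. It is dense, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By Lemma \ref{disjoint}, $Z(Z-1)$ is at most the number of ordered pairs of disjoint balanced subsurfaces.

Consider first the pairs whose union has connected complement. By the integration formula, (V1), (V2) and \eqref{mean}, their expected number is $(1+o(1))\E[Z_0]^2$. By (V3), the other pairs have expected number $O(L^Ce^Lg^{-2m-1})=o(1)$.

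Together with Lemma \ref{loss} and \eqref{mean}, this shows that $\E[Z]\to\infty$ and $\E[Z^2]\le(1+o(1))\E[Z]^2$. Hence $\Prob(Z>0)\ge\E[Z]^2/\E[Z^2]\to1$.
\end{proof}

\section{Arbitrary Riemannian metrics}\label{secmetrics}

We prove Theorem \ref{metrics}. By \cite{YY80} and Buser's inequality $h^2\le4\lambda_1$ of Cheeger type, bounded genera are absorbed in the constant $C$; here only Cheeger's inequality $h^2\le4\lambda_1$ is used. So assume that $g$ is large.

Write the given metric as $e^{2\varphi}$ times the metric of a hyperbolic surface $X$. Let $\mu$ be its area measure, normalized so that $\mu(X)=1$. Distances, balls, gradients and $dA$ refer to the hyperbolic metric. Dirichlet energy is the same for both metrics. Put
\[
R=\tfrac18\log g,\qquad \epsilon=g^{-1/4}.
\]

\begin{lemma}\label{sphere}
There is a smooth map $u$ from $X$ to the unit sphere of some $\mathbb R^N$ such that:
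\begin{enumerate}
\item $u$ is $\sigma$-Lipschitz, where $\sigma^2\le\frac18+CR^{-2}$;
\item $|\langle u_x,u_y\rangle|\le\epsilon$ whenever $d(x,y)\ge2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_z\ge0$ be the first Dirichlet eigenfunction of the ball of radius $R$ about $z\in\Hy$, extended by zero, with $\|k_z\|_2=1$. It is radial, and its energy is at most $\frac14+CR^{-2}$ \cite{Che75}. By rotational symmetry, the derivative of $z\mapsto k_z\in L^2(\Hy)$ in any unit direction has squared norm equal to half that energy.

For $x\in X$ choose a lift $\tilde x$, and define a unit vector of $L^2(X)$ by
\[
u_x(y)=\Big(\sum_{\tilde y\text{ lifting }y}k_{\tilde x}(\tilde y)^2\Big)^{1/2}.
\]
It does not depend on the lift. The triangle inequality on each fiber gives $\|u_x-u_{x'}\|\le\|k_{\tilde x}-k_{\tilde x'}\|$ for any lifts, so (1) holds. Also $u_x$ is supported in $B(x,R)$, so the inner product in (2) vanishes.

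Finally, project to a large finite-dimensional subspace, smooth, and normalize. Since $X$ is compact, this changes $u$ and its Lipschitz bound by arbitrarily little.
\end{proof}

\noindent\textbf{Case 1: $\mu(B(x,2R))\le\epsilon$ for all $x$.}
Then $\iint|\langle u_x,u_y\rangle|\,d\mu\,d\mu\le2\epsilon$. Use the coordinates of $u$ as test functions:
\[
\lambda_1(1-2\epsilon)\le\lambda_1\Big(1-\Big|\int u\,d\mu\Big|^2\Big)\le\int|\nabla u|^2dA\le2\sigma^2\cdot4\pi(g-1).
\]
This is the first inequality of Theorem \ref{metrics}.

For the second, let $\xi$ be a standard Gaussian vector in $\mathbb R^N$, and put $f(x)=\langle\xi,u_x\rangle$. Then $f(x)$ has variance $1$. The gradient $\nabla f(x)$ is independent of $f(x)$ and has covariance at most $\sigma^2I$. So $\mathbb E|\nabla f(x)|\le\sigma\sqrt{\pi/2}$.

Almost surely $0$ is a regular value of $f$. By the Kac--Rice formula, the expected length of $\{f=0\}$ in the given metric is
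\[
\frac1{\sqrt{2\pi}}\int e^\varphi\,\mathbb E|\nabla f|\,dA\le\frac\sigma2\int e^\varphi dA\le\frac\sigma2\sqrt{4\pi g}.
\]
The variable $\mu\{f>0\}$ has mean $\frac12$ and variance
\[
\frac1{2\pi}\iint\arcsin\langle u_x,u_y\rangle\,d\mu\,d\mu\le\epsilon .
\]
So it lies within $\epsilon^{1/3}$ of $\frac12$ with probability at least $1-\epsilon^{1/3}$. For some $\xi$ in this event, the length is at most $(1-\epsilon^{1/3})^{-1}$ times its expectation. Hence $h\le(1+C\epsilon^{1/3})\,\sigma\sqrt{4\pi g}$, as required.

\medskip
\noindent\textbf{Case 2: $\mu(B(x,2R))>\epsilon$ for some $x$.}
We use a cutoff function, as in \cite{Kor93}. The ball $B(x,2R)$ is covered by $Ce^{2R}$ unit balls. So some unit ball has measure at least $\epsilon_1=cg^{-1/2}$.

Choose $\rho\le1$ such that some ball $B(z,\rho)$ has measure at least $\epsilon_1$, while all balls of radius $\rho/2$ have measure less than $\epsilon_1$. Then $\mu(B(z,2\rho))\le C\epsilon_1\le\frac12$. Let $\psi$ be the linear cutoff equal to $1$ on $B(z,\rho)$ and to $0$ outside $B(z,2\rho)$. Its energy is at most $C$, and its variance is at least $\epsilon_1/2$. So $\lambda_1\le C/\epsilon_1=O(\sqrt g)$. Cheeger's inequality then gives $h^2=O(\sqrt g)$.

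\medskip
This proves both inequalities. Finally, \cite{AM25} gives $\lambda_1(X)\area(X)\ge(\pi-o(1))g$ in probability. Hence $\Lambda_1(g)\sim\pi g$.\qed

\section{Isoperimetric profile and Cheeger constant}\label{secprofile}

\begin{lemma}\label{parallel}
Let $\Sigma\ne X$ be a nonempty geodesic subsurface. If $\area(\Sigma)\le v<\area(X)$, then
\[
\I_X(v)^2\le\ell(\partial\Sigma)^2+(v-\area(\Sigma))^2 .
\]
\end{lemma}

\begin{proof}
Let $\nu(t)$ be the length of the set of points of $\partial\Sigma$ whose outer normal segment of length $t$ is a shortest path to $\Sigma$. It is nonincreasing and at most $\ell(\partial\Sigma)$. Choose $t$ with $\area(N_t(\Sigma))=v$. Then
\[
\Per(N_t(\Sigma))\le\nu(t)\cosh t,\qquad v-\area(\Sigma)=\int_0^t\nu(u)\cosh u\,du\ge\nu(t)\sinh t .
\]
The claim follows from $\cosh^2t=1+\sinh^2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Put $\tau=\log(g/v)\to\infty$.

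For the upper bound, take any $X\in\M_g$ and $m=\lceil\pi v/2\tau^2\rceil$. Then $m\to\infty$ and $\log(g/m)\sim\tau$. So Proposition \ref{all} gives $\Sigma$ with $|\chi(\Sigma)|=m$ and $\ell(\partial\Sigma)\le(2+o(1))m\tau$. By Lemma \ref{parallel},
\[
\I_X(v)^2\le v^2-4\pi mv+(4+o(1))m^2\tau^2=v^2\Big(1-\frac{\pi^2+o(1)}{\tau^2}\Big).
\]

For the lower bound, fix $\omega$ and let $X$ satisfy the conclusion of Proposition \ref{low}. Let $A$ be a domain of area $v$ with $\Per(A)\le v$. By Lemma \ref{F}(1), $\area(A^*)\le2v$.

Since $v\tau=o(g)$, Lemma \ref{lowall} shows that each component $\Sigma$ of $A^*$ satisfies $\ell(\partial\Sigma)\ge2\tau'|\chi(\Sigma)|$, where $\tau'=\lambda(v)\sim\tau$. Choose $r$ with $\pi\sinh r=\tau'$. Then $F_r(A)\ge F_r^*(A^*)\ge0$, that is,
\[
\frac{\Per(A)}v\ge\tanh r=\frac{\tau'}{\sqrt{\tau'^2+\pi^2}}=1-\frac{\pi^2+o(1)}{2\tau^2}.
\]
Since $\omega$ is arbitrary, this holds in probability. In particular it holds for some $X\in\M_g$.
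\end{proof}

\begin{proof}[Proof of Corollary \ref{cheeger}]
The upper bound is Theorem \ref{metrics} with $\area(X)=4\pi(g-1)$.

For the lower bound, let $X$ satisfy the conclusion of Proposition \ref{low}, and put $\sinh r=h_0$. By Lemma \ref{lowall}, $F_r^*\ge0$ on every geodesic subsurface of at most half the total area. For any domain $A$, this applies to the straightening of $A$ or to that of its complement. Lemma \ref{F}(1) then gives
\[
\Per(A)\ge\tanh r\cdot\min\{\area(A),\area(X\setminus A)\}.
\]
So $h(X)\ge h_0/\sqrt{1+h_0^2}$. Let $h_0\to\frac{\log2}\pi$ and $\omega\to\infty$.
\end{proof}

\section{Further questions}\label{questions}

\subsection{The second term for growing $m$}
Theorem \ref{fixed} suggests that the lower bound in Theorem \ref{main} is the right one.

\begin{question}
If $m\to\infty$ and $m=o(g)$, does a random surface satisfy
\[
\pi H_m(X)=\log\tfrac gm-(3+o(1))\log\log\tfrac gm\ ?
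\]
\end{question}

\subsection{Extremality at the macroscopic scale}
By Corollary \ref{cheeger}, the Cheeger constant of a random surface is within a factor $1.65$ of the maximum over $\M_g$.

\begin{question}
Is this factor asymptotically $1$, as it is for $\lambda_1$?
\end{question}

\end{document}
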